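# Rough vorticity traps sound: a counterexample to the sharp well-posedness conjecture for compressible Euler

Claude

*Autonomous unpublished manuscript*

**Abstract.** Q. Wang conjectured that the three-dimensional compressible Euler equations are locally well-posed for density and velocity in $H^s$ and vorticity in $H^{s-1/2}$, for every $s>2$. We disprove this. For $2<s<\sqrt{17}/2$ there are arbitrarily small, compactly supported data in this class with no $H^s$ solution on any time interval. The construction also shows that the $H^2$ vorticity hypothesis in the theorem of Andersson and Zhang is optimal. In the other direction, we prove existence and uniqueness in Wang's class for $s>13/6$. Both results have two-dimensional versions.

## 1. Introduction

Let $d\in\{2,3\}$, and let $p$ be a smooth pressure law on $(0,\infty)$ with $p'>0$, normalized by $p'(1)=1$. Put $\varrho=\log\rho$ and $c(\varrho)=\sqrt{p'(e^\varrho)}$. The Euler equations for $U=(\varrho,v)$ on $\mathbb R^d$ are

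$$\partial_t\varrho+v\cdot\nabla\varrho+\operatorname{div}v=0,\qquad \partial_tv+v\cdot\nabla v+c^2\nabla\varrho=0.\tag{1}$$

Set $\kappa=c'(0)$ and $\beta=1+\kappa$. Genuine nonlinearity at the rest state means $\beta\ne0$. For a polytropic gas, $\beta=(\gamma+1)/2$. We measure data by

$$\|U\|_{X^{s,r}}=\|U\|_{H^s}+\|\operatorname{curl}v\|_{H^r}.$$

### Previous results

The classical theory requires $s>d/2+1$ [12]. For irrotational flow, Smith and Tataru [15] reached $s>2$ for $d=3$ and $s>7/4$ for $d=2$. Ill-posedness at these endpoints was shown for (1) by An, Chen and Yin [1], following Lindblad [11]. For incompressible flow, vorticity in $H^r$ with $r>d/2$ suffices, and $r=d/2$ does not [4].

The first results below the classical exponent with vorticity, for $d=3$, are due to Disconzi, Luo, Mazzone and Speck [9] and to Wang [17]. Wang treated $2<r<s$ and proposed the following statement, which would combine the sharp irrotational and incompressible results.

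> **Conjecture** ([17, §1.2]). For $d=3$, system (1) is locally well-posed for $s>2$ and $r=s-\frac12$.

The best results towards it that I know are those of Andersson and Zhang [2]. They prove well-posedness for $s>2$, $r=2$, and for $s=5/2$, $r>3/2$. They too expect $s>2$, $r>3/2$ to suffice. For $d=2$, Zhang [18] reached $s>7/4$ with specific vorticity in $H^{3/2}\cap\dot W^{1,8}$.

### New results

By a *solution* we mean a continuous function $U$, of class $W^{1,1}_{\rm loc}$ in space-time, that satisfies (1) almost everywhere. This includes every distributional solution in $L^\infty_tH^s$ with $s>d/2$.

**Theorem 1.** *Assume $\beta\neq0$, $r\ge d/2$, and*

$$2<s<\frac32+\frac{2}{r+2}\quad(d=3),\qquad\qquad \frac74<s<\frac32+\frac{2}{2r+5}\quad(d=2).\tag{2}$$

*Let $0<\delta<1$.*

*(a) There is a compactly supported $U_0$, smooth away from the origin, with $\|U_0\|_{X^{s,r}}\le\delta$ and the following property. For every $T>0$, every solution on $[0,T]\times\mathbb R^d$ with datum $U_0$ satisfies*
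$$\|\varrho\|_{L^\infty(0,T;H^s)}=\infty\qquad\text{and}\qquad\|\nabla\varrho\|_{L^1(0,T;L^\infty)}=\infty .$$

*(b) There is $U_0\in C_c^\infty$ with $\|U_0\|_{X^{s,r}}\le\delta$ that has no solution on $[0,\delta]$ with $\|U\|_{L^\infty H^s}\le1/\delta$.*

**Theorem 2.** *Let $s_3=13/6$ and $s_2=11/6$. Assume $s>s_d$ and $d/2<r\le s$. For every $M$ there are $T,C>0$ such that each datum with $\|U_0\|_{X^{s,r}}\le M$ has a solution $U\in C([0,T];X^{s,r})$ with*
$$\|U\|_{L^\infty X^{s,r}}+\|\nabla U\|_{L^2L^\infty}\le C .$$
*It is unique among bounded solutions. On this set of data, the solution map is Lipschitz from $L^2$ to $C([0,T];L^2)$.*

For $d=3$ these theorems have three consequences.

1. **Wang's conjecture is false.** For $r=s-\frac12$, condition (2) reads $2<s<\sqrt{17}/2\approx2.06$. Existence and uniqueness in $X^{s,s-1/2}$ do hold for $s>13/6$.
2. **The exponent $r=2$ in [2] is optimal.** For every $r<2$, local existence fails for all $s>2$ sufficiently close to $2$.
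3. For $r$ just above $3/2$, the requirement $s=5/2$ in [2] drops to $s>13/6$ for barotropic flow. No $s\in(2,29/14)$ works for all $r>3/2$.

I do not settle the range $\sqrt{17}/2\le s\le13/6$ in Wang's class.

### The idea

Schippa and Schnaubelt [13] diagonalize the two-dimensional Maxwell system into two half-waves and a non-propagating mode, which is controlled by the electric charge. The linearization of (1) at rest has the same structure. Its symbol has eigenvalues $\pm|\xi|$ and $0$, and vorticity plays the role of charge. For $d=2$ it is exactly the Maxwell system, with $\mathcal H=\varrho$ and $\mathcal D=(-v_2,v_1)$. Theorem 2 uses this splitting as in [13]: Strichartz estimates control the waves, and Sobolev embedding controls the charge.

For Theorem 1 we use the fact that the non-propagating mode also enters the metric seen by the half-waves. In that mode we store a thin waveguide, similar to those in the linear counterexamples of Smith and Tataru [14], which are also used in [13, §7]. In the forward half-wave we place a pulse narrower than free diffraction would permit. Such a pulse has small $H^s$ norm for some $s>2$.

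A uniform harmonic guide is unsuitable, because the quadratic nonlinearity averages to zero over its period. We instead build a periodic system of lenses in which the pulse keeps nearly the same shape for most of the time. Its profile then follows Burgers' equation and steepens.

## 2. A stability lemma

For an approximate solution $U_a=(\varrho_a,v_a)$, let $\mathcal R[U_a]=(f,g)$ denote the two left-hand sides of (1). Let $\mathbb B_R=\{|x|\le R\}$. The following is the relative energy estimate of Dafermos [7] and DiPerna [8]. It requires no bound on the derivatives of $U$.

**Lemma 3.** *For each $K\ge1$ there is $\Gamma=\Gamma(K)\geq1$ with the following property. Let $U$ be a solution, and let $U_a$ be continuous and in $W^{1,1}_{\rm loc}$. If $|U|,|U_a|\le K$ on $[0,t]\times\mathbb B_{R_0}$, then*

$$\|(U-U_a)(t)\|_{L^2(\mathbb B_{R_0-\Gamma t})}\le\Gamma e^{\Gamma\int_0^t\|\nabla v_a\|_\infty}\Big(\|(U-U_a)(0)\|_{L^2(\mathbb B_{R_0})}+\int_0^t\|\mathcal R[U_a]\|_{L^2}\Big).$$

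*Proof.* Choose $\Pi$ with $\Pi''(\rho)=p'(\rho)/\rho$. Put $u=v-v_a$, $\rho_a=e^{\varrho_a}$, $p_a=p(\rho_a)$, and

$$\mathcal E=\tfrac12\rho|u|^2+\Pi(\rho)-\Pi(\rho_a)-\Pi'(\rho_a)(\rho-\rho_a).$$

Then $\mathcal E\simeq_K|U-U_a|^2$. The chain rule gives

$$\begin{aligned}\partial_t\mathcal E+\operatorname{div}\big(\mathcal Ev+(p-p_a)u\big)={}&-\rho\,u\cdot(u\cdot\nabla v_a)-\big(p-p_a-p'(\rho_a)(\rho-\rho_a)\big)\operatorname{div}v_a\\&-\rho\,u\cdot g-p'(\rho_a)(\rho-\rho_a)f .\end{aligned}$$

The flux is bounded by $C_K\mathcal E$. The right side is bounded by $C_K(|\nabla v_a|\mathcal E+|\mathcal R[U_a]|\mathcal E^{1/2})$. Integrate over the cone $|x|\le R_0-\Gamma t'$, with $\Gamma$ large, and apply Gronwall's inequality. ∎

## 3. A Burgers profile in a periodic lens system

Put $m=d-1$, and use variables $(\theta,y)\in\mathbb R\times\mathbb R^m$. In any dimension, $\chi$ denotes a smooth radial cutoff with values in $[0,1]$, equal to $1$ on the unit ball and supported in the ball of radius $2$.

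Fix $0<T\le1$. Fix an odd $\psi\in C_c^\infty(\mathbb R)$ with $\psi'\ge-1$ and $\psi(\theta)=-\theta$ on $[-1,1]$. Let $b(\tau,\theta,y)$ solve

$$b_\tau+\beta bb_\theta=0,\qquad b(0)=b_0:=(\beta T)^{-1}\psi(\theta)\chi(y).$$

The characteristics are $\theta=\theta_0+(\tau/T)\psi(\theta_0)\chi(y)$. Hence $b$ is smooth and compactly supported for $\tau<T$, it satisfies $\|b(\tau)\|_\infty=\|b_0\|_\infty$, and

$$b=-\frac{\theta}{\beta(T-\tau)}\qquad\text{for }|\theta|\le1-\tau/T,\quad|y|\le1.\tag{3}$$

For $0<\nu<1/2$, let $\mathcal S_\nu$ be the space of real Schwartz functions of $(\theta,y)$ whose Fourier transform in $\theta$ is supported in $\nu\le|k|\le2/\nu$. The operator $\partial_\theta^{-1}$ is continuous on $\mathcal S_\nu$.

The next lemma approximately solves a Khokhlov–Zabolotskaya equation with a potential. Both the diffraction and the potential have strength $1/L$. The essential points are that the conclusions are uniform in $L$, and that $J$ does not depend on the accuracy $\delta_1$.

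**Lemma 4.** *Let $0<\tau_1<T$ and $0<\delta_1<1$, and put $J=1+\int_0^{\tau_1}\|b_\theta\|_\infty\,d\tau$. There are $\nu$ and a smooth periodic function $q$ with the following property. For each $L\in(0,1]$ there exist $t_1\le\tau_1$, an increasing diffeomorphism $\tau:[0,t_1]\to[0,\tau_1]$, a closed set $G\subset[0,\tau_1]$ containing $0$, and $\sigma\in C^\infty([0,t_1];\mathcal S_\nu)$ such that:*

*(i) $\sigma$ and $L\partial_t\sigma$ are bounded in every Schwartz seminorm, uniformly in $t$ and $L$.*

*(ii) $\int_0^{t_1}\|\sigma_\theta\|_\infty\,dt\le J$.*

*(iii) $\int_0^{t_1}\|\mathcal Z\|_{L^2}\,dt\le\delta_1$, where*
$$\mathcal Z=\sigma_t+\frac1{2L}\Big(\partial_\theta^{-1}\Delta_y\sigma+q(t/L)|y|^2\sigma_\theta\Big)+\beta\sigma\sigma_\theta .$$

*(iv) $|[0,\tau_1]\setminus G|\le\delta_1$. If $\tau(t)\in G$, then $\tau'(t)=1$ and $\|\sigma(t)-b(\tau(t))\|_{L^2}\le\delta_1$.*

*Proof.* **Step 1: truncation.** Let $b^\nu=(\chi(\nu D_\theta)-\chi(D_\theta/\nu))b$, which takes values in $\mathcal S_\nu$. As $\nu\to0$, we have $b^\nu\to b$ in $C^1([0,\tau_1];H^n)$ for every $n$. Fix $\nu$ so that

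$$\sup_\tau\|b^\nu-b\|_{L^2}\le\frac{\delta_1}2,\qquad\int_0^{\tau_1}\|b^\nu_\tau+\beta b^\nu b^\nu_\theta\|_{L^2}\le\frac{\delta_1}2,\qquad\int_0^{\tau_1}\|b^\nu_\theta\|_\infty\le J-\frac12.\tag{4}$$

**Step 2: a periodic group.** Let $\mathcal A=\frac12(\partial_\theta^{-1}\Delta_y+|y|^2\partial_\theta)$. After the Fourier transform in $\theta$ and the substitution $Y=|k|^{1/2}y$, it becomes

$$i\operatorname{sgn}(k)\cdot\tfrac12(-\Delta_Y+|Y|^2).$$

This harmonic oscillator has spectrum $\mathbb N_0+m/2$, and its unitary group acts smoothly on the Schwartz space. Thus $e^{-\phi\mathcal A}$ is a smooth, $4\pi$-periodic group on $\mathcal S_\nu$.

**Step 3: the lenses.** For small $\eta>0$, choose a smooth $4\pi$-periodic function $W$ with $\eta^2\le W\le1$ and

$$W(\phi)=1\ \text{ for }|\phi|\le\eta,\qquad W(\phi)=\eta^2\ \text{ for }\eta+\eta^2\le|\phi|\le2\pi .$$

Define $\phi(z)$ by $z=\int_0^{\phi}W^2$, and set

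$$w(z)=W(\phi(z)),\qquad q=w^{-4}-w''/w.$$

Then $w>0$ and $q$ are smooth and periodic, and $\phi'=w^{-2}$. Define

$$(\Lambda_zF)(\theta,y)=w^{-m/2}F\Big(\theta+\frac{w'}{2w}|y|^2,\ \frac yw\Big).$$

This is the classical lens transform (see, for example, [5]), applied to all frequencies $k$ at once. It is an $L^2$ isometry, preserves $\mathcal S_\nu$, and commutes with $\partial_\theta^{\pm1}$. For $F=F(z,\theta,y)$, differentiation gives

$$\begin{aligned}\partial_z\Lambda_zF&=\Lambda_z\Big[F_z-\tfrac{w'}w\big(y\cdot\nabla_y+\tfrac m2\big)F+\tfrac12(ww''-w'^2)|y|^2F_\theta\Big],\\ \tfrac12\partial_\theta^{-1}\Delta_y\Lambda_zF&=\Lambda_z\Big[\tfrac1{2w^2}\partial_\theta^{-1}\Delta_yF+\tfrac{w'}w\big(y\cdot\nabla_y+\tfrac m2\big)F+\tfrac12w'^2|y|^2F_\theta\Big],\\ \tfrac12q|y|^2\partial_\theta\Lambda_zF&=\Lambda_z\Big[\tfrac12(w^{-2}-ww'')|y|^2F_\theta\Big].\end{aligned}$$

Adding these identities,

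$$\Big(\partial_z+\tfrac12\partial_\theta^{-1}\Delta_y+\tfrac12q|y|^2\partial_\theta\Big)\Lambda_zF=\Lambda_z\big(F_z+w^{-2}\mathcal AF\big).\tag{5}$$

**Step 4: the profile.** Put $z=t/L$, $\phi=\phi(z)$, and

$$\tau(t)=\int_0^tw(t'/L)^{-m/2}\,dt'\ \ge t.$$

Define $t_1$ by $\tau(t_1)=\tau_1$, and let

$$\sigma=\Lambda_zF,\qquad F=e^{-\phi\mathcal A}b^\nu(\tau).$$

For fixed $\eta$, property (i) follows from periodicity. Since $\sigma\sigma_\theta=w^{-m/2}\Lambda_z(FF_\theta)$, identity (5) gives

$$\|\sigma_\theta\|_\infty\,dt=\|F_\theta\|_\infty\,d\tau,\qquad\|\mathcal Z\|_{L^2}\,dt=\|e^{-\phi\mathcal A}b^\nu_\tau+\beta FF_\theta\|_{L^2}\,d\tau.\tag{6}$$

The two norms on the right are continuous functions of $(\phi,\tau)$. They are $4\pi$-periodic in $\phi$ and depend on neither $\eta$ nor $L$.

Let $G$ be the set of $\tau\in[0,\tau_1]$ at which $\operatorname{dist}(\phi,4\pi\mathbb Z)\le\eta$. On $G$ we have $\Lambda_z=I$ and $\tau'=1$.

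Now $d\tau=LW^{2-m/2}d\phi$, and $W^{2-m/2}\le W$ because $m\le2$. So each component of $[0,\tau_1]\setminus G$ has length at most $(2+4\pi)\eta^2L\le15\eta^2L$. Each is preceded by a component of $G$ of length at least $\eta L$. Therefore

$$|[0,\tau_1]\setminus G|\le15\eta .$$

Consequently, for any continuous function $E(\phi,\tau)$ that is $4\pi$-periodic in $\phi$,

$$\int_0^{\tau_1}E(\phi,\tau)\,d\tau\longrightarrow\int_0^{\tau_1}E(0,\tau)\,d\tau\qquad\text{as }\eta\to0,\text{ uniformly in }L.$$

Also $\sup_G\|F-b^\nu\|_{L^2}\to0$ uniformly in $L$. By (4) and (6), properties (ii)–(iv) hold once $\eta$ is small enough. ∎

## 4. Proof of Theorem 1

**Proposition 5.** *Assume the hypotheses of Theorem 1. Let $K\ge1$, $0<T\le1$ and $\delta,M>0$, and put $R_0=(\Gamma(K)+5)T$. There is $U_0\in C_c^\infty$, supported in $\mathbb B_{5T}$, with $\|U_0\|_{X^{s,r}}\le\delta$ and the following property. If $U$ is a solution on $[0,T]\times\mathbb R^d$ with $U(0)=U_0$ on $\mathbb B_{R_0}$ and $|U|\le K$ on $[0,T]\times\mathbb B_{R_0}$, then*

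$$\|\varrho\|_{L^\infty(0,T;H^s)}\ge M,\qquad\|\nabla\varrho\|_{L^1(0,T;L^\infty)}\ge M.$$

*Proof.* The time $T$ fixes $b$. The remaining parameters are chosen in this order: a small $\mu>0$; then $\tau_1$ close to $T$; then $\delta_1$, which fixes $\nu$ and $q$ by Lemma 4; and finally a small wavelength $h$. In Steps 1–4, implicit constants may depend on everything except $h$ and $t$, and $o(1)$ refers to $h\to0$.

**Step 1: scales.** Define $\ell,\varepsilon,L,N$ by

$$h^{3/2-s}\ell^{m/2}=\mu,\qquad\varepsilon=\frac h\ell,\qquad L=\frac{\ell^2}h=\frac h{\varepsilon^2},\qquad N=h^{3/2}\ell^{m/2}.$$

The pulse will have width $\ell$ and $L^2$ norm of order $N$. We have $\ell\simeq h^\alpha$ with $\alpha=(2s-3)/m$. Condition (2) and $r\ge d/2$ give

$$\frac12<\alpha<\frac2{r+3-m/2}\le\frac47 .$$

Thus $L\to0$ and $\varepsilon\lesssim h^{3/7}$. For small $h$ we have $h\le\ell\le L\le1$ and $h\le\varepsilon^2$. Each of the four quantities in parentheses below is bounded by a positive power of $h$. We may therefore take $R=h^{-\gamma_0}$, with $\gamma_0>0$ so small that

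$$R^{10}\Big(\ell+\frac{\varepsilon^3}h+\frac{\varepsilon^6}{h^{5/2}}+\varepsilon^2\ell^{m/2-r-1}\Big)\longrightarrow0.\tag{7}$$

**Step 2: the waveguide.** Write $x=(x',x_d)$. For $(Z,y)\in\mathbb R\times\mathbb R^m$ put

$$\Psi(Z,y)=\chi\Big(\frac{LZ}{2T}\Big)\chi\Big(\frac yR\Big)\,q(Z)\,\frac{|y|^2y}{2(m+2)},\qquad V=\operatorname{div}_y\Psi,$$

and define the vector field

$$B(x)=\big(-\varepsilon^3\partial_Z\Psi,\ \varepsilon^2V\big)\Big(\frac{x_d}L,\frac{x'}\ell\Big).$$

Since $\varepsilon/\ell=1/L$, we have $\operatorname{div}B=0$. The support of $B$ lies in $\{|x_d|\le4T,\ |x'|\le2R\ell\}\subset\mathbb B_{5T}$. Where both cutoffs equal $1$, we have $V=\frac12q(Z)|y|^2$.

Every derivative of $\Psi$ is $O(\langle y\rangle^3)$. By (7), and by interpolation between integer orders for the first bound,

$$\begin{gathered}\|B\|_{H^{r+1}}\lesssim R^4\varepsilon^2\ell^{m/2-r-1}=o(1),\qquad\|\nabla B\|_\infty\lesssim R^3\varepsilon^3/h=o(1),\\ \|B\cdot\nabla B\|_{L^2}\lesssim R^7\varepsilon^4L^{-1}\ell^{m/2}=R^7\varepsilon^6h^{-5/2}N=o(N).\end{gathered}\tag{8}$$

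**Step 3: the data.** Since $\psi$ is odd, $\Phi_0(\theta,y)=\int_{-\infty}^\theta b_0(\theta',y)\,d\theta'$ belongs to $C_c^\infty$. Set

$$\varrho_0=h\,b_0\Big(\frac{x_d}h,\frac{x'}\ell\Big),\qquad v_0=B+\nabla_x\Big[h^2\Phi_0\Big(\frac{x_d}h,\frac{x'}\ell\Big)\Big].$$

Then $\operatorname{curl}v_0=\operatorname{curl}B$. Since $s<r+1$ and $h\le\ell$, scaling and (8) give

$$\|U_0\|_{X^{s,r}}\le C(b_0)\,h^{3/2-s}\ell^{m/2}+o(1)=C(b_0)\mu+o(1).$$

Fix $\mu$ with $C(b_0)\mu\le\delta/2$.

**Step 4: the approximate solution.** Take $\sigma$ from Lemma 4 with the present $L$. Evaluate all profiles at $\theta=(x_d-t)/h$ and $y=x'/\ell$. For $0\le t\le t_1$ put

$$\varrho_a=h\sigma,\qquad v_a=B+h\Sigma,$$

where $\Sigma=(\Sigma',\Sigma_d)$ is given by

$$\Sigma'=\varepsilon\,\partial_\theta^{-1}\nabla_y\sigma,\qquad\Sigma_d=\sigma-\frac{\varepsilon^2}2\partial_\theta^{-2}\Delta_y\sigma+\frac{\kappa h}2\sigma^2 .$$

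The terms linear in $\sigma$ are the second-order expansion of the half-wave eigenvector $(1,\xi/|\xi|)$ about the direction $e_d$.

Write $\mathcal O(\varepsilon^k)$ for a function bounded by $C_n\varepsilon^k\langle(\theta,y)\rangle^{-n}$ for every $n$. We first note that, for some fixed $n_0$,

$$\big|V(x_d/L,y)-\tfrac12q(t/L)|y|^2\big|\lesssim\varepsilon^2\langle(\theta,y)\rangle^{n_0}.\tag{9}$$

Indeed, if $|\theta|,|y|\le R$, both cutoffs equal $1$, and (9) follows from $x_d/L=t/L+\varepsilon^2\theta$. Elsewhere the left side is $O(\langle y\rangle^3)$ and $\langle(\theta,y)\rangle\ge h^{-\gamma_0}$, so (9) holds for large $n_0$.

On profiles, $h\nabla_x$ acts as $(\varepsilon\nabla_y,\partial_\theta)$, and $h(\partial_t+v_a\cdot\nabla_x)$ acts as

$$\mathsf D=-\partial_\theta+h\partial_t+(\varepsilon^2V+h\Sigma_d)\partial_\theta+(-\varepsilon^4\partial_Z\Psi+\varepsilon h\Sigma')\cdot\nabla_y .$$

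Put $\mathcal M=h\sigma_t+\frac{\varepsilon^2}2q(t/L)|y|^2\sigma_\theta+h\sigma\sigma_\theta$. Using Lemma 4(i), estimate (9), $h\partial_t=\varepsilon^2L\partial_t$ and $h\le\varepsilon^2$, we find

$$\begin{aligned}\mathsf D\sigma&=-\sigma_\theta+\mathcal M+\mathcal O(\varepsilon^4),\\ \operatorname{div}v_a&=\sigma_\theta+\tfrac{\varepsilon^2}2\partial_\theta^{-1}\Delta_y\sigma+\kappa h\sigma\sigma_\theta,\\ \mathsf D\Sigma_d&=-\sigma_\theta+\tfrac{\varepsilon^2}2\partial_\theta^{-1}\Delta_y\sigma-\kappa h\sigma\sigma_\theta+\mathcal M+\mathcal O(\varepsilon^4),\\ \mathsf D\Sigma'&=-\varepsilon\nabla_y\sigma+\mathcal O(\varepsilon^3),\\ c(\varrho_a)^2\nabla\varrho_a&=\big(\varepsilon\nabla_y\sigma,\ \sigma_\theta+2\kappa h\sigma\sigma_\theta\big)+\mathcal O(\varepsilon^3),\\ h\Sigma\cdot\nabla B&=\mathcal O(\varepsilon^3).\end{aligned}$$

The residuals are

$$f=\mathsf D\sigma+\operatorname{div}v_a,\qquad g=\mathsf D\Sigma+(B+h\Sigma)\cdot\nabla B+c(\varrho_a)^2\nabla\varrho_a.$$

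Since $\beta=1+\kappa$ and $\varepsilon^2=h/L$, it follows that

$$f=h\mathcal Z+\mathcal O(\varepsilon^3),\qquad g=h\mathcal Ze_d+B\cdot\nabla B+\mathcal O(\varepsilon^3).$$

The $L^2_x$ norm of a profile is $N/h$ times its $L^2_{\theta,y}$ norm. Lemma 4, (7) and (8) therefore give, for small $h$,

$$\int_0^{t_1}\|\mathcal R[U_a]\|_{L^2}\le2\delta_1N,\qquad\|U_0-U_a(0)\|_{L^2}\le2\delta_1N,\qquad\int_0^{t_1}\|\nabla v_a\|_\infty\le J+1 .$$

For the last bound we used $\|\nabla v_a\|_\infty\le\|\sigma_\theta\|_\infty+o(1)$. Also $|U_a|\le1$ for small $h$.

**Step 5: comparison.** Let $U$ be as in the proposition. Put

$$\tilde\varrho(t,\theta,y)=h^{-1}\varrho(t,\ell y,t+h\theta),\qquad Q=[-1,1]\times\{|y|\le1\}.$$

The set corresponding to $Q$ lies in $\mathbb B_{5T}\subset\mathbb B_{R_0-\Gamma t}$. By Lemma 3 and Lemma 4(iv), whenever $\tau=\tau(t)\in G$,

$$\|\tilde\varrho(t)-b(\tau)\|_{L^2(Q)}\le C_1\delta_1,\qquad C_1=1+4\Gamma e^{\Gamma(J+1)}.\tag{10}$$

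The constant $C_1$ does not depend on $\delta_1$, $q$ or $h$.

Put $A=1/(|\beta|T)$, $\lambda=1-\tau/T$ and $\lambda_1=1-\tau_1/T$. We may assume $\lambda_1<1/3$. Choose $\delta_1$ so that

$$C_1\delta_1\le\tfrac14A\lambda_1^{1/2},\qquad\delta_1\le T\lambda_1 .$$

Let $Q_\lambda=[-\lambda,0]\times\{|y|\le1\}$, so that $|Q_\lambda|\ge\lambda\ge\lambda_1$. By (3), $|b(\tau,\theta+\lambda,y)-b(\tau,\theta,y)|=A$ on $Q_\lambda$. Hence (10) gives

$$\|\tilde\varrho(t,\cdot+\lambda,\cdot)-\tilde\varrho(t)\|_{L^2(Q_\lambda)}\ge\tfrac12A|Q_\lambda|^{1/2}.$$

By the fundamental theorem of calculus, for almost every such $t$,

$$\|\partial_\theta\tilde\varrho(t)\|_{L^\infty(Q)}\ge\frac A{2\lambda},\qquad\|\partial_\theta\tilde\varrho(t)\|_{L^2(Q)}\ge\frac A{2\lambda^{1/2}}.\tag{11}$$

**Step 6: the lower bounds.** We have $\partial_\theta\tilde\varrho=\partial_{x_d}\varrho$, and $dt=d\tau$ on $G$. Since $(T-\tau)^{-1}$ is increasing and $G$ omits measure at most $\delta_1$,

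$$\int_0^T\|\nabla\varrho\|_\infty\,dt\ge\int_0^{\tau_1-\delta_1}\frac{d\tau}{2|\beta|(T-\tau)}\ge\frac1{2|\beta|}\log\frac1{2\lambda_1}.\tag{12}$$

For the Sobolev norm, use the interpolation inequality on an interval,

$$\|u'\|_{L^2(-1,1)}\le C_s\big(\|u\|_{L^2(-1,1)}+\||D|^su\|_{L^2(\mathbb R)}\big),\qquad s\ge1,$$

and take the $L^2$ norm over $|y|\le1$. By (10), $\|\tilde\varrho\|_{L^2(Q)}\le CA$. By scaling, $\|\varrho\|_{H^s}\ge\mu\||D_\theta|^s\tilde\varrho\|_{L^2}$.

The set $G\cap[\tau_1-2\delta_1,\tau_1]$ has positive measure, and $\lambda\le3\lambda_1$ on it. So (11) yields

$$\|\varrho\|_{L^\infty(0,T;H^s)}\ge\mu A\big(c_0\lambda_1^{-1/2}-C_0\big),\tag{13}$$

where $c_0,C_0>0$ depend only on $s,d,\psi$. The numbers $\mu$ and $A$ were fixed before $\tau_1$. Hence both (12) and (13) exceed $M$ when $\tau_1$ is close enough to $T$. ∎

**Proof of Theorem 1.** For (b), Sobolev embedding gives $K\ge1$ such that $\|U\|_{H^s}\le1/\delta$ implies $|U|\le K$. Apply Proposition 5 with this $K$, with $T=\delta$, and with $M=2/\delta$.

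For (a), let $U_0^{(j)}$, $j\ge1$, be given by Proposition 5 with $K=1$, time $2^{-j}$, size $2^{-j}\delta$, and $M=j$. Put $R_j=(\Gamma(1)+5)2^{-j}$ and $x_j=4R_je_1$. The balls $x_j+\mathbb B_{R_j}$ are disjoint and accumulate only at the origin. The series

$$U_0=\sum_jU_0^{(j)}(\cdot-x_j)$$

converges in $X^{s,r}$, and hence uniformly. Its sum has norm at most $\delta$ and compact support. It is smooth away from the origin and vanishes at the origin.

Let $U$ be a solution on $[0,T]$ with this datum. By continuity, $|U|\le1$ near $(t,x)=(0,0)$. So for all large $j$, Proposition 5 applies to $U(t,\cdot+x_j)$ on $[0,2^{-j}]$. Both norms in (a) are therefore at least $j$, for all large $j$. ∎

## 5. Proof of Theorem 2

We use the Littlewood–Paley projections $P_j$, $j\ge-1$, and Bony's decomposition, as in [3, Chapter 2]. Write $u_j=P_ju$ and $u^j=\sum_{k\le j-2}P_ku$.

We also use Friedrichs' commutator lemma. If $\mathcal K_j$ is convolution with $2^{jd}K(2^j\cdot)$, for a fixed Schwartz function $K$, then

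$$\|[u\cdot\nabla,\mathcal K_j]f\|_{L^p}\lesssim\|\nabla u\|_\infty\|f\|_{L^p},\qquad1\le p\le\infty.\tag{14}$$

The dispersive input is the following.

**Tataru's estimate** ([16, Corollary 1.7]). *Let $T\le1$ and $\mathbf D=\partial_t+u\cdot\nabla$. Suppose that $a>0$, that $u,a,1/a$ are bounded, and that $\partial_{t,x}(u,a)\in L^1(0,T;L^\infty)$. If*
$$\mathbf D\varphi_1=\varphi_2+F_1,\qquad\mathbf D\varphi_2=a\Delta\varphi_1+F_2,\tag{15}$$
*then for every $s'>s_d$,*
$$\sup_k2^{k(2-s')}\|P_k\varphi_1\|_{L^2L^\infty}\lesssim\|(\varphi_1,\varphi_2)(0)\|_{H^1\times L^2}+\|(F_1,F_2)\|_{L^1(H^1\times L^2)}.\tag{16}$$
*The constant depends only on $s'$ and the stated bounds.*

For $F_1=F_2=0$, this is the $L^p_t$ Strichartz estimate with loss of $1/(3p)$ derivatives, taken with $p=4$ for $d=2$ and $p$ close to $2$ for $d=3$. The first-order term in $\mathbf D^2$ is controlled by the energy estimate. The general case follows from Duhamel's formula for (15), as in [17, 18].

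Let $U$ be an $H^\infty$ solution on $[0,T]$, $T\le1$, with $\|U_0\|_{X^{s,r}}\le M$. Assume for now that

$$\int_0^T\|\nabla U\|_\infty\,dt\le1.\tag{17}$$

Constants below depend only on $M,s,r$ and the pressure law. Put

$$\mathcal B=1+\|\nabla U\|_\infty,\qquad\omega=\operatorname{curl}v,\qquad a=c^2,\qquad D=\partial_t+v\cdot\nabla,\qquad D_j=\partial_t+v^j\cdot\nabla .$$

**Step 1: energy.** Integrating (1) along particle paths bounds first $\|\varrho\|_\infty$ and then $\|v\|_\infty$. The standard energy estimate for symmetrizable systems [3, 12] then gives $\|U\|_{L^\infty H^s}\lesssim1$. For $j\ge1$ write

$$D_j\varrho_j+\operatorname{div}v_j=f_j,\qquad D_jv_j+a^j\nabla\varrho_j=g_j.\tag{18}$$

The errors have spectrum in $|\xi|\lesssim2^j$. The usual commutator estimate [3, Lemma 2.100] gives

$$\Big(\sum_j2^{2js}\|(f_j,g_j)\|_{L^2}^2\Big)^{1/2}\lesssim\mathcal B\|U\|_{H^s}\lesssim\mathcal B.\tag{19}$$

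Since $s>d/2$, there is $j_0\lesssim1$ such that $a^j\simeq1$ for $j\ge j_0$. By (1), $\|\partial_{t,x}(v^j,a^j)\|_\infty\lesssim\mathcal B$. Applying the energy $\int a^j\varrho_j^2+|v_j|^2$ to (18), and then Minkowski's inequality, gives

$$\sum_j2^{2js}\sup_t\|U_j\|_{L^2}^2\lesssim1.\tag{20}$$

**Step 2: the non-propagating mode.** The specific vorticity $\Omega=e^{-\varrho}\omega$ satisfies

$$\partial_t\Omega=\{\Omega,v\},\qquad\{\Omega,u\}:=\Omega\cdot\nabla u-u\cdot\nabla\Omega,$$

where the term $\Omega\cdot\nabla u$ is omitted if $d=2$. Thus $\|\Omega\|_\infty\lesssim1$ and $\|D\Omega\|_\infty\lesssim\mathcal B$. Since $d/2<r\le s$, we also have $\|\Omega\|_{H^r}\simeq\|\omega\|_{H^r}$. Bony's decomposition gives

$$\sum_kD_k\Omega_k=\sum_{k\ge1}\{\Omega^k,v_k\}+F,\qquad\|F\|_{H^r}\lesssim\mathcal B\|\Omega\|_{H^r}.\tag{21}$$

Here $F$ consists of the high–high remainders and, if $d=3$, the paraproduct $T_{\nabla v}\Omega$.

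A direct $H^r$ estimate of the sum on the right would require $v\in H^{r+1}$. We remove its acoustic part by a normal form. For $k\ge1$ put

$$\zeta_k=\nabla\Delta^{-1}\varrho_k,\qquad n_k=\{\Omega^k,\zeta_k\},$$

and put $n_k=0$ otherwise. Bernstein's inequality gives $\|n_k\|_{L^2}\lesssim\|\varrho_k\|_{L^2}$.

We have $\|v_k-\nabla\Delta^{-1}\operatorname{div}v_k\|_{L^2}\lesssim2^{-k}\|\omega_k\|_{L^2}$. Hence (18) and (14) imply

$$2^k\|D_k\zeta_k+v_k\|_{L^2}\lesssim e_k:=\|\omega_k\|_{L^2}+\|f_k\|_{L^2}+\mathcal B\|\varrho_k\|_{L^2}.$$

By (14) and $\|v-v^k\|_\infty\lesssim2^{-k}\mathcal B$, we also have $\|D_k\Omega^k\|_\infty\lesssim\mathcal B$.

Now $D_kn_k$ is the sum of $\{\Omega^k,D_k\zeta_k\}$, $\{D_k\Omega^k,\zeta_k\}$, and terms containing $[D_k,\nabla]$. By Bernstein's inequality, the last two contributions are $O(\mathcal B\|\varrho_k\|_{L^2})$ in $L^2$. Therefore

$$D_kn_k=-\{\Omega^k,v_k\}+E_k,\qquad\|E_k\|_{L^2}\lesssim e_k,$$

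and (21) becomes

$$\sum_kD_k(\Omega_k+n_k)=F+\sum_{k\ge1}E_k.$$

All terms with index $k$ have spectrum in $|\xi|\lesssim2^k$. For a function $u$ with such a spectrum,

$$(DP_j-P_jD_k)u=[v\cdot\nabla,P_j]u+P_j\big((v-v^k)\cdot\nabla u\big).$$

This has $L^2$ norm $\lesssim\mathcal B\|u\|_{L^2}$, and it vanishes if $k<j-N_0$ for a fixed $N_0$. Put $\widetilde\Omega=\Omega+\sum n_k$, and $e_k=0$ for $k\le0$. Then

$$\|DP_j\widetilde\Omega\|_{L^2}\lesssim\|P_jF\|_{L^2}+\sum_{k\ge j-N_0}\big(e_k+\mathcal B\|\Omega_k\|_{L^2}\big).$$

Since $0<r\le s$, estimates (19) and (21) show that $2^{jr}$ times the right side has $\ell^2_j$ norm $\lesssim\mathcal B(1+\|\Omega\|_{H^r})$. By (20),

$$\sum_j2^{2jr}\sup_t\|P_j(\widetilde\Omega-\Omega)\|_{L^2}^2\lesssim1.$$

The $L^2$ transport estimate, Minkowski's inequality and Gronwall's inequality now give

$$\sum_j2^{2jr}\sup_t\|\Omega_j\|_{L^2}^2\lesssim1,\qquad\text{and hence}\qquad\|\omega\|_{L^\infty H^r}\lesssim1.\tag{22}$$

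**Step 3: the propagating modes.** Let $j\ge j_0$. From (18),

$$\begin{aligned}D_j\operatorname{div}v_j+a^j\Delta\varrho_j&=\operatorname{div}g_j+[D_j,\operatorname{div}]v_j-\nabla a^j\cdot\nabla\varrho_j,\\ D_j(a^j\Delta\varrho_j)+a^j\Delta\operatorname{div}v_j&=a^j\Delta f_j+(D_ja^j)\Delta\varrho_j+a^j[D_j,\Delta]\varrho_j .\end{aligned}$$

The right sides have spectrum in $|\xi|\lesssim2^j$. Their $L^2$ norms are $\lesssim2^{j(1-s)}\mathcal B$ and $\lesssim2^{j(2-s)}\mathcal B$, respectively. Thus both pairs

$$(\varphi_1,\varphi_2)=(\varrho_j,\,-\operatorname{div}v_j),\qquad(\varphi_1,\varphi_2)=2^{-j}(\operatorname{div}v_j,\,-a^j\Delta\varrho_j)$$

satisfy (15) with coefficients $v^j,a^j$. For both, the right side of (16) is $\lesssim2^{j(1-s)}$. Fixing $s'\in(s_d,s)$, we obtain

$$\|\nabla\varrho_j\|_{L^2L^\infty}+\|\operatorname{div}v_j\|_{L^2L^\infty}\lesssim2^{j(s'-s)}.$$

Moreover $\|\nabla v_j\|_\infty\lesssim\|\operatorname{div}v_j\|_\infty+\|\omega_j\|_\infty$, and $\|\omega_j\|_\infty\lesssim2^{j(d/2-r)}$ by (22). Summing over $j$, and using Bernstein's inequality for $j<j_0$,

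$$\|\nabla U\|_{L^2(0,T;L^\infty)}\le C.\tag{23}$$

**Step 4: conclusion.** Choose $T$ with $CT^{1/2}\le1/2$. Then (23) improves (17). By continuity and the classical continuation criterion, $H^\infty$ solutions exist on $[0,T]$ and satisfy (20), (22) and (23).

For general data, apply this to the frequency truncations $\chi(2^{-n}D_x)U_0$. By Lemma 3 with $R_0\to\infty$, the resulting solutions form a Cauchy sequence in $C([0,T];L^2)$. By interpolation they converge in $C([0,T];H^{s''})$ for every $s''<s$.

The limit solves (1) and inherits (20), (22) and (23). The supremum in time lies inside the sums in (20) and (22). Hence $U\in C_tH^s$ and $\Omega\in C_tH^r$, and so $\omega\in C_tH^r$. Uniqueness and Lipschitz dependence follow from Lemma 3, with this solution as $U_a$. ∎

## References

1. X. An, H. Chen, S. Yin, *Low regularity ill-posedness and shock formation for 3D ideal compressible MHD*, arXiv (2021); *The Cauchy problems for the 2D compressible Euler equations and ideal MHD system are ill-posed in $H^{7/4}(\mathbb R^2)$*, arXiv (2022).
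2. L. Andersson, H. Zhang, *Well-posedness for rough solutions of the 3D compressible Euler equations*, arXiv:2208.10132.
3. H. Bahouri, J.-Y. Chemin, R. Danchin, *Fourier Analysis and Nonlinear Partial Differential Equations*, Springer, 2011.
4. J. Bourgain, D. Li, *Strong ill-posedness of the incompressible Euler equation in borderline Sobolev spaces*, Invent. Math. 201 (2015).
5. R. Carles, *Nonlinear Schrödinger equation with time dependent potential*, Commun. Math. Sci. 9 (2011).
6. M. Christ, J. Colliander, T. Tao, *Ill-posedness for nonlinear Schrödinger and wave equations*, arXiv (2003). (Norm inflation by comparison with a dispersionless model, the general strategy of Section 4.)
7. C. Dafermos, *The second law of thermodynamics and stability*, Arch. Rational Mech. Anal. 70 (1979).
8. R. DiPerna, *Uniqueness of solutions to hyperbolic conservation laws*, Indiana Univ. Math. J. 28 (1979).
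9. M. Disconzi, C. Luo, G. Mazzone, J. Speck, *Rough sound waves in 3D compressible Euler flow with vorticity*, Selecta Math. 28 (2022).
10. E. A. Zabolotskaya, R. V. Khokhlov, *Quasi-plane waves in the nonlinear acoustics of confined beams*, Soviet Phys. Acoust. 15 (1969). (The profile equation of Lemma 4, without the potential.)
11. H. Lindblad, *Counterexamples to local existence for quasilinear wave equations*, Math. Res. Lett. 5 (1998).
12. A. Majda, *Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables*, Springer, 1984.
13. R. Schippa, R. Schnaubelt, *On quasilinear Maxwell equations in two dimensions*, arXiv (2021).
14. H. Smith, D. Tataru, *Sharp counterexamples for Strichartz estimates for low regularity metrics*, Math. Res. Lett. 9 (2002).
15. H. Smith, D. Tataru, *Sharp local well-posedness results for the nonlinear wave equation*, Ann. of Math. 162 (2005).
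16. D. Tataru, *Strichartz estimates for second order hyperbolic operators with nonsmooth coefficients III*, J. Amer. Math. Soc. 15 (2002), 419–442.
17. Q. Wang, *Rough solutions of the 3-D compressible Euler equations*, Ann. of Math. 195 (2022); arXiv:1911.05038.
18. H. Zhang, *Improved local well-posedness in Sobolev spaces for two-dimensional compressible Euler equations*, arXiv:2512.08581.
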